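\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
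\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Smoothing stable maps via general points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the obstructions to smoothing a stable map through general points are local. Suppose that one component of a map of genus $g$ passes through $g+1$ very general points. Then the map is a limit of smooth curves with prescribed tangency as soon as this holds in a formal neighbourhood of the other components and of finitely many special points. The target may be singular and may degenerate arbitrarily, and tangency may be imposed along arbitrary subschemes. The number $g+1$ is sharp. The proof keeps a given local smoothing intact, and changes the copy of the complex numbers in its ring of functions. We deduce that the smoothing of rational tails is governed by contact valuations alone. As an application, we express counts of rational curves through a general point, in an arbitrary degeneration, as sums of products of local multiplicities.
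\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Overview}
Logarithmic, orbifold and naive stable maps all compactify the same space, that of smooth curves with prescribed tangency to a divisor. Battistella, Nabijou and Ranganathan compare the three theories in genus zero \cite{BNR}. Their key step is a smoothing theorem, which identifies the limits of smooth curves when the target is an Artin fan.

The same question on a geometric target is what separates virtual counts from actual ones. It is much harder, for three reasons.
\begin{enumerate}[(i)]
\item A component may lie in a subvariety along which the tangent bundle is negative.
\item A subcurve of positive genus may be contracted, or mapped by a special linear series.
\item The target, its boundary or its degeneration may fail to be logarithmically smooth.
\end{enumerate}
In each case the obstruction space is typically nonzero, and the moduli space has several components. There is an evident necessary condition for smoothability: it must be possible to smooth the map in a neighbourhood of the offending part of the curve. The conditions which this imposes are nonlinear and may involve jets of high order. One would expect to need a correspondingly large amount of positivity on the rest of the curve in order to globalise a local solution.

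We show that a fixed amount suffices, depending only on the genus. It is enough that one component passes through $g+1$ general points.

\subsection{Main results}
Fix a countable algebraically closed field $k\subset\CC$, and write
\[ R_0=k[[\pi]]\subset R=\CC[[\pi]]. \]
The \textbf{target} is a separated $R_0$-scheme $\Xcal$ of finite type, with special fibre $X$. It is equipped with closed subschemes $D_1,\ldots,D_r$ whose intersections with $X$ are nowhere dense in $X$. Every complex variety, and every algebraic one-parameter family of complex varieties, gives a target for suitable $k$. Let $X^{\sm}\subseteq X$ be the locus where $\Xcal$ is smooth over $R_0$. A tuple in $X^{\sm}(\CC)^m$ is \textbf{general} if it lies over a generic point of the $k$-scheme $(X^{\sm})^m$. This excludes countably many subvarieties.

Fix contact orders $c_{ij}\in\NN$, and let $f\colon (C,p_1,\ldots,p_n)\to X$ be a prestable map over $\CC$. A \textbf{smoothing} of $f$ is a family of prestable maps to $\Xcal$ over $R$ with special fibre $f$, whose generic fibre has smooth source and pulls $D_i$ back to $\sum_j c_{ij}p_j$. For a closed subset $Z\subset C$, a \textbf{local smoothing along $Z$} is defined in the same way, with $C$ replaced by its formal completion along $Z$: see Definition~\ref{def: local smoothing}.

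\begin{maintheorem}\label{thm: A}
Let $f\colon C\to X$ be a prestable map of genus $g$, and let $C_0\subseteq C$ be either
\begin{enumerate}[(a)]
\item an irreducible component passing through a general $(g+1)$-tuple of points, or
\item when $g=0$, any union of components each of which passes through a general point.
\end{enumerate}
Let $U\subset C_0$ be a dense affine open set avoiding the nodes, the markings, and the preimages of the $D_i$ and of $X\setminus X^{\sm}$. Then $f$ has a smoothing if and only if it has a local smoothing along each connected component of $C\setminus U$.
\end{maintheorem}

Nothing is assumed about the remaining components. In genus zero the theorem applies to every stable map whose image contains a general point. The statement is false with $g$ points in place of $g+1$: see Example~\ref{ex: sharp}. Definition~\ref{def: mobile} gives a weaker hypothesis, under which the points may be spread over several components. In Section~\ref{sec: criteria} we solve the local problem for contracted components of any genus, on any simple normal crossings pair.

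When the remaining components form rational trees, the local problem turns out not to depend on jets at all. Suppose that $f_0\colon C_0\to X$ is a smooth curve through a general point of an irreducible component $Y\subseteq X$. For each $z\in C_0$, the order of vanishing at $z$ defines a \textbf{contact valuation} $v_z$ on $k(Y)$. It records the tangency at $z$ with every divisor on every blowup of $Y$ over $k$.

\begin{maintheorem}\label{thm: B}
Let $\Xcal$ be projective, and let $f_0\colon C_0\to X$ be a smooth curve of genus $g$ through a general $(g+1)$-tuple. Fix a curve class and contact orders. Whether rational trees can be attached to $f_0$ so as to produce a smoothable map with these data depends only on the class of $f_0$ and on its contact valuations.
\end{maintheorem}

The criterion is given in Theorem~\ref{thm: valuations}. It is a conjunction of conditions on the individual valuations, and these do not involve the genus or the class of $C_0$. Thus a degeneration which is observed in one family of curves occurs in every other family with the same contact valuation, provided that the latter passes through enough general points.

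In genus zero the passage from local to global also respects multiplicities. The following is stated precisely as Theorem~\ref{thm: count}.

\begin{maintheorem}\label{thm: C}
Let $\Xcal$ be a flat projective degeneration and let $Y$ be a generically reduced component of $X$. Suppose that the number $N$ of rational curves through a general point of the generic fibre, with given nonzero class and contact orders, is finite. After a ramified base change we have
\[ N=\sum_{C_0}\ \sum_{(\beta_z,J_z)}\ \prod_{z\in C_0} m(v_z;\beta_z,J_z). \]
The first sum is over rational curves through the generic point of $Y$. The second is over the ways of distributing the remaining class and the markings among the points of $C_0$. The multiplicity $m(v;\beta,J)$ counts local smoothings, and does not depend on $C_0$.
\end{maintheorem}

All terms are nonnegative, and the degeneration need not be logarithmically smooth.

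\subsection{Changing the constants}
A local smoothing can almost never be extended as it stands, since there is an infinite-dimensional space of them. It consists of a formal scheme $\Vcal$, a morphism $\Vcal\to\Xcal$, and an embedding $\CC\to\Gamma(\Vcal,\OO_\Vcal)$. Smoothness of the generic fibre and its contact orders are properties of the first two items. We are therefore free to vary the third, by letting the constants become functions along the curve.

Our main technical result, Theorem~\ref{thm: lifting}, says that this freedom is sufficient. \emph{Every local deformation is isomorphic, as a formal scheme over $\Xcal$, to the completion of a global deformation.} The isomorphism is linear over $k[[\pi]]$ but not over $\CC[[\pi]]$. It preserves the thickness of each node and the order of vanishing of each local function on $\Xcal$ along each component. The global smoothing therefore has the tropicalisation prescribed by the local one, including its edge lengths.

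\subsection{Context}
For a smooth curve in a smooth target, Theorem~\ref{thm: A} reduces to the classical fact that curves through enough general points are unobstructed: see \cite[II.3]{Kollar} for genus zero. The standard smoothing techniques, such as those of \cite{HH} and \cite[II.7]{Kollar}, also proceed by showing that an obstruction group vanishes. So do the lifting theorem of Nishinou--Siebert \cite{NS} and the recent removal of contacts with exceptional divisors by Xu \cite{Xu}. Stable maps through a general point are often obstructed, and Wu \cite{Wu} studies the resulting boundary contributions to Gromov--Witten invariants.

Smoothability criteria for obstructed maps are known mainly for projective space in genus one and two \cite{Vakil,RSW,BNR1,BC}. Ekholm and Shende \cite{ES} give a necessary condition for contracted components in any genus. Tangency conditions in genus zero are treated by Gathmann \cite{Gathmann} and in \cite{BNR}. The prototypes of Theorem~\ref{thm: C} are the formulas of Caporaso--Harris \cite{CH} and Abramovich--Bertram \cite{AB}.

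Our proof uses formal patching in the manner of Ferrand--Raynaud \cite{FR}. Replacing parameters by functions is the principle behind Gromov's sprays \cite{Gromov}; here the parameters are supplied by $\CC/k$. Keel and Yu \cite{KY} exploit genericity over a smaller field to glue rational curves in log Calabi--Yau varieties. The tails of Section~\ref{sec: tails} generalise the wedges used in the Nash problem \cite{Reguera}. Moving a wedge from one arc to another is an idea of Fern\'andez de Bobadilla \cite{FdB} in the case of surfaces.

\subsection{Limitations and future work}
Our results concern actual curves. They do not compare virtual classes, and we do not settle the higher genus conjecture of \cite{BNR}. In positive genus they say nothing about maps on which the general points are spread too thinly. Finally, we solve the local problem only in special cases, and we give no general formula for the multiplicities $m(v;\beta,J)$. It would be useful to compute these for toric degenerations, whose logarithmic structures are singular.

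\subsection{Strategy}
We deform $f|_U$ arbitrarily and compare the result with the local smoothing on the punctured discs where the two overlap. To first order, the discrepancy is a Laurent series with values in the normal sheaf. Each $k$-derivation of $\CC$ gives a normal vector field along the curve. Changing the constants alters the discrepancy by such a field, multiplied by a function on the local smoothing. These functions, together with the functions on $U$, account for all Laurent series up to codimension $g$. Of the general points, $g$ make up this deficit, and the last one supplies all normal directions. The discrepancy can then be removed order by order.

\subsection*{Conventions and notation}
All rings are $k$-algebras. A map to $X$ from a curve over a field $F\supseteq k$ means a $k$-morphism, or equivalently an $F$-morphism to $X_F$. We write $T_X$ for the tangent bundle of $X^{\sm}$ over $k$. We may replace $\pi$ by a root at the outset, so that finitely many local smoothings are defined over the same base.

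We use two facts about characteristic zero without comment. Every field extension is formally smooth, and every subfield of a complete local ring is contained in a coefficient field \cite[\S\S26, 28]{Matsumura}.

\section{Patching essentials}\label{sec: patching}

\subsection{Local deformations}
Let $F\supseteq k$ be an algebraically closed field and let $C$ be a projective $F$-scheme of dimension one. It need not be nodal or reduced. Put $g=h^1(C,\OO_C)$. Let $j\colon U\hookrightarrow C$ be an affine open subset which is smooth of pure dimension one. Let $Z=C\setminus U$, and let $\widehat C$ be the formal completion of $C$ along $Z$.

A \textbf{branch} is a point $b$ of the smooth compactification of $U$ which is not in $U$. It lies over a point $z(b)\in Z$, and has a local field $K_b=F((t_b))$. Set $K=\prod_b K_b$. Regarding $K_b$ as a skyscraper sheaf at $z(b)$, we have an exact sequence
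\begin{equation}\label{eqn: MV}
0\to\OO_C\to\OO_{\widehat C}\oplus j_\star\OO_U\to\bigoplus_b K_b\to0.
\end{equation}
To see this, let $\mathcal J$ be a high power of the ideal of $Z$. By the Artin--Rees lemma it has no sections supported in $Z$, so it is a torsion-free sheaf on the reduced closure of $U$. Completion changes neither $\OO_C/\mathcal J$ nor the torsion sheaf $j_\star\OO_U/\mathcal J$, and \eqref{eqn: MV} follows.

\begin{definition}
A \textbf{thickening} of $\widehat C$ or of $U$ is a Noetherian formal scheme over $\Spf R_0$ on which $\pi$ is a nonzerodivisor, together with an identification of $\{\pi=0\}$ with $\widehat C$ or $U$. A \textbf{field of constants} on a thickening $\Vcal$ is a homomorphism $\kappa\colon F\to\Gamma(\Vcal,\OO_\Vcal)$ lifting the given $F$-structure. A \textbf{local deformation} of $f\colon C\to X$ along $Z$ consists of a thickening $\Vcal$ of $\widehat C$, a field of constants, and an $R_0$-morphism $\varphi\colon\Vcal\to\Xcal$ extending $f$.
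\end{definition}

For a thickening $\Vcal$ of $\widehat C$ we write $A=\Gamma(\Vcal,\OO_\Vcal)$. This ring is $\pi$-adically complete, so a field of constants makes it an $F[[\pi]]$-algebra.

Each branch $b$ defines a prime of $\widehat\OO_{\Vcal,z(b)}$ which is minimal over $\pi$. The localisation at this prime reduces modulo $\pi$ to the field $K_b$. It is therefore a discrete valuation ring with uniformiser $\pi$. We denote its completion by $B_b$.

\subsection{Patching}

\begin{lemma}\label{lem: patching}
Let $\Vcal$ and $\Ucal$ be thickenings of $\widehat C$ and $U$. Let $\gamma_b\colon\Gamma(\Ucal,\OO_\Ucal)\to B_b$ be $R_0$-homomorphisms lifting the Laurent expansions. For $m\geq1$ define a sheaf of rings on $C$ by
\[ \OO_{C_m}=\ker\Big(\OO_\Vcal/\pi^m\oplus j_\star(\OO_\Ucal/\pi^m)\to\bigoplus_b B_b/\pi^m\Big). \]
\begin{enumerate}[(i)]
\item The $C_m$ form a compatible system of schemes flat over $R_0/\pi^m$, with $C_1=C$.
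\item Suppose that the $F$-structure of $C$ lifts compatibly to the $C_m$. Then they are the truncations of a flat projective $F[[\pi]]$-scheme $\Ccal$, whose completion along $Z$ is $\Vcal$.
\item In this case, $R_0$-morphisms $\Vcal\to\Xcal$ and $\Ucal\to\Xcal$ which extend $f$ and agree on each $B_b$ are induced by a unique morphism $\Ccal\to\Xcal$.
\end{enumerate}
\end{lemma}

\begin{proof}
The source and target of the displayed map are flat over $R_0/\pi^m$. Since $j$ is affine, its reduction modulo $\pi$ is the surjection in \eqref{eqn: MV}. The map is therefore surjective, and its kernel is flat and commutes with reduction. It follows that $\OO_{C_{m+1}}$ is a square-zero extension of $\OO_{C_m}$ by $\OO_C$. This proves (i).

In (ii) each $C_m$ is proper and flat over $F[\pi]/\pi^m$. An ample line bundle on $C$ lifts to all $C_m$ because $H^2(C,\OO_C)=0$. Grothendieck's existence theorem \cite[5.4.5]{EGA} produces $\Ccal$. The morphism from $\Vcal$ to the completion of $\Ccal$ along $Z$ is an isomorphism modulo $\pi$. Both structure sheaves are $\pi$-adically complete and have no $\pi$-torsion, so it is an isomorphism.

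In (iii) the two morphisms define a homomorphism $f^{-1}\OO_\Xcal\to\OO_{C_m}$ for each $m$. The resulting formal morphism is algebraic, since $\Ccal$ is proper and $\Xcal$ is separated of finite type \cite[5.4.1]{EGA}.
\end{proof}

\subsection{Functions on a local deformation}
Let $\Vcal$ be a thickening of $\widehat C$ with a field of constants. Denote by $\overline A\subseteq K$ the image of $A$. When $Z$ has positive genus, not every function on $\widehat C$ extends to $\Vcal$. The next lemma bounds the failure in terms of $g$.

\begin{lemma}\label{lem: functions}
Let $\Delta$ be a reduced effective divisor on $U$. We have
\begin{equation}\label{eqn: enough functions}
\overline A+\Gamma(U,\OO(\Delta))=K
\end{equation}
in each of the following cases.
\begin{enumerate}[(i)]
\item $H^1(C,\OO_C(\Delta))=0$.
\item $\Delta$ has at least $g$ points on each component of $U$, and lies in a suitable dense open subset of the divisors of its multidegree.
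\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Ucal=\Spf\OO(U)[[\pi]]$. Since $U$ is smooth, we may choose the $\gamma_b$ to be $F[[\pi]]$-linear. Lemma~\ref{lem: patching} gives a curve $\Ccal$, to which $\Delta$ extends as a constant divisor on $\Ucal$. Twisting the sequence defining $\OO_{C_m}$, taking cohomology and passing to the limit gives an exact sequence
\[ A\oplus\Gamma(U,\OO(\Delta))[[\pi]]\to\prod_b B_b\to H^1(\Ccal,\OO(\Delta)). \]
Exactness survives in the limit because the groups $H^0(C_m,\OO(\Delta))$ have finite length, and so satisfy the Mittag-Leffler condition.

Let $Q$ be the cokernel of the first map. The module $H^1(\Ccal,\OO(\Delta))$ is generated by $h^1(C,\OO_C(\Delta))$ elements. As $F[[\pi]]$ is a discrete valuation ring, so is its submodule $Q$. Reducing $Q$ modulo $\pi$ gives
\begin{equation}\label{eqn: codim}
\dim_F K/\big(\overline A+\Gamma(U,\OO(\Delta))\big)\leq h^1(C,\OO_C(\Delta)).
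\end{equation}
This proves (i).

For (ii), let $O=\prod_b F[[t_b]]$. Then $\overline A$ is a subalgebra of $O$. The intersection $O\cap\OO(U)$ consists of the locally constant functions, so \eqref{eqn: codim} with $\Delta=0$ shows that $O/\overline A$ is finite-dimensional. Its annihilator in $\overline A$ is an ideal of $O$ of finite codimension. Hence $\overline A$ contains $\prod_b t_b^NF[[t_b]]$ for some $N$.

By Serre duality on the compactification of $U$, every linear form on $K$ which kills $\overline A+\OO(U)$ is therefore of the form
\[ \phi\mapsto\sum_b\Res_b(\phi\,\omega),\qquad\omega\in\Gamma(U,\Omega_{U/F}). \]
By \eqref{eqn: codim}, the differentials which occur form a space $W$ of dimension at most $g$. The linear form kills $\Gamma(U,\OO(\Delta))$ only if $\omega$ vanishes on $\Delta$. An element of $W$ which vanishes at $g$ sufficiently general points of each component of $U$ is zero, and (ii) follows.
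\end{proof}

\section{Geometry of general points}\label{sec: general}

\noindent From now until Section~\ref{sec: tails} we take $F=\CC$ and fix a map $f\colon C\to X$.

\subsection{Mobile components}
Let $C^\circ\subseteq C$ be the set of points at which $C$ is a smooth curve and which map to $X^{\sm}$. A component \textbf{passes through} a tuple if the tuple is the image of distinct points of $C^\circ$ lying on that component.

\begin{definition}\label{def: mobile}
A union $C_0\subseteq C$ of irreducible components is \textbf{mobile} if there are distinct points $q_1,\ldots,q_l\in C_0\cap C^\circ$ with the following properties.
\begin{enumerate}[(i)]
\item Each irreducible component of $C_0$ contains a further point $q\in C^\circ$ such that the tuple $(f(q),f(q_1),\ldots,f(q_l))$ is general.
\item Either $H^1(C,\OO_C(q_1+\cdots+q_l))=0$, or each irreducible component of $C_0$ contains at least $g$ of the $q_i$.
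\end{enumerate}
\end{definition}

Both hypotheses of Theorem~\ref{thm: A} imply mobility, with $l=g$. Note that if the image of a generically reduced component contains a general point, then all but countably many points of that component have general image. This is because $X$ has only countably many closed subsets.

\subsection{Normal fields from derivations}
Consider the coherent sheaf
\[ N_f=\operatorname{coker}(df\colon T_{C^\circ/\CC}\to f^\star T_X) \]
on $C^\circ$. A derivation $\partial\in\Der_k(\CC)$ extends to a derivation $\tilde\partial$ of the functions on any affine open subset of $C^\circ$, by smoothness. Then
\[ df(\tilde\partial):=\tilde\partial\circ f^\star \]
is a section of $f^\star T_X$. Two extensions differ by a vector field on the curve. We thus obtain a well-defined $\CC$-linear map
\[ \nu\colon\Der_k(\CC)\to\Gamma(C^\circ,N_f). \]

\begin{lemma}\label{lem: evaluation}
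Let $q_0,\ldots,q_l\in C^\circ$ be points whose images form a general tuple. Then the evaluation of $\nu$
\[ \Der_k(\CC)\to\bigoplus_{i=0}^l N_f|_{q_i} \]
is surjective.
\end{lemma}

\begin{proof}
The tuple embeds the function field of a component of $(X^{\sm})^{l+1}$ into $\CC$. Every $k$-derivation from this field to $\CC$ extends to $\CC$. Write $q_i^\star$ for evaluation at $q_i$. It follows that
\[ \partial\mapsto(\partial\circ q_i^\star\circ f^\star)_i \]
maps $\Der_k(\CC)$ onto $\bigoplus_i f^\star T_X|_{q_i}$. The derivations $\partial\circ q_i^\star$ and $q_i^\star\circ\tilde\partial$ from $\OO_{C,q_i}$ to $\CC$ agree on $\CC$, so they differ by a tangent vector to $C$. The class of $\partial\circ q_i^\star\circ f^\star$ in $N_f|_{q_i}$ is therefore $\nu(\partial)(q_i)$.
\end{proof}

\subsection{The linearised problem}

\begin{proposition}\label{prop: linear}
Let $C_0$ be mobile, let $U\subseteq C_0\cap C^\circ$ be a dense affine open subset, and let $\Vcal$ be a thickening of $\widehat C$ with a field of constants. Then every element $(e_b)$ of $\bigoplus_b f^\star T_X\otimes K_b$ can be written as
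\begin{equation}\label{eqn: decomposition}
e_b=\xi+df(\zeta_b)+\sum_{i=1}^s\overline h_i\,df(\tilde\partial_i).
\end{equation}
Here $\xi\in\Gamma(U,f^\star T_X)$ and $\zeta_b\in T_{U/\CC}\otimes K_b$, each $\overline h_i$ lies in $\overline A$, and each $\tilde\partial_i$ is a derivation of $\OO(U)$ extending some $\partial_i\in\Der_k(\CC)$.
\end{proposition}

\begin{proof}
Take points $q_1,\ldots,q_l$ as in Definition~\ref{def: mobile}. The surjectivity in Lemma~\ref{lem: evaluation} is a Zariski open condition on the points, by Nakayama's lemma. So is the vanishing of $H^1$. We may therefore move the points along their components so that the following hold.
\begin{enumerate}[(1)]
\item The divisor $\Delta=q_1+\cdots+q_l$ lies in $U$, and $N_f$ is locally free near $\Delta$.
\item Equation \eqref{eqn: enough functions} holds.
\item Each component of $U$ contains a point $q$ such that $\nu$ surjects onto $N_f|_q\oplus N_f|_\Delta$.
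\end{enumerate}
Here (2) uses Lemma~\ref{lem: functions}. By (3) there are derivations $\partial_1,\ldots,\partial_s$ such that the sections $\nu(\partial_i)$ vanish on $\Delta$ and generate $N_f$ at every generic point of $U$.

The image of $(e_b)$ in $\bigoplus_b N_f\otimes K_b$ is then equal to $\sum_i\phi_i\,\nu(\partial_i)$ for some $\phi_i\in K$. By (2) we can write $\phi_i=\overline h_i+u_i$, with $\overline h_i\in\overline A$ and $u_i\in\Gamma(U,\OO(\Delta))$. The section $\sum_i u_i\,\nu(\partial_i)$ is regular on $U$, and it lifts to a section $\xi$ of $f^\star T_X$ because $U$ is affine. This gives \eqref{eqn: decomposition}.
\end{proof}

\section{Local--global comparisons}\label{sec: comparison}

\subsection{Lifting}
The following holds for any projective scheme $C$ of dimension one.

\begin{theorem}\label{thm: lifting}
Let $C_0\subseteq C$ be mobile for $f\colon C\to X$, and let $Z$ be the complement of a dense affine open subset $U\subseteq C_0\cap C^\circ$. Let $\varphi\colon\Vcal\to\Xcal$ be a local deformation of $f$ along $Z$. Then there exist
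\begin{enumerate}[(i)]
\item a flat projective $R$-scheme $\Ccal$ with special fibre $C$;
\item an $R_0$-morphism $\Ccal\to\Xcal$ extending $f$;
\item an isomorphism over $\Xcal$ between $\Vcal$ and the completion of $\Ccal$ along $Z$, which is the identity modulo $\pi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Ucal=\Spf\OO(U)[[\pi]]$. We consider triples $(\kappa,\gamma,\psi)$ consisting of
\begin{itemize}
\item a field of constants $\kappa\colon\CC\to A$;
\item homomorphisms $\gamma_b\colon\OO(U)\to B_b$ which lift the Laurent expansions and agree with $\kappa$ on $\CC$;
\item an $R_0$-morphism $\psi\colon\Ucal\to\Xcal$ extending $f|_U$.
\end{itemize}
Such a triple exists. We take the given $\kappa$, then obtain $\gamma_b$ from the smoothness of $U$ over $\CC$, and $\psi$ from the smoothness of $\Xcal$ along the image of the affine scheme $U$.

Each $\gamma_b$ extends $\pi$-adically to a morphism $\Spf B_b\to\Ucal$. We thus have two $R_0$-morphisms
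\[ \psi\circ\gamma_b,\ \varphi\colon\Spf B_b\to\Xcal. \]
Say that the triple has \textbf{order $m$} if these agree modulo $\pi^m$ for every $b$. Every triple has order $1$. We show that a triple of order $m$ is congruent modulo $\pi^m$ to a triple of order $m+1$.

Modulo $\pi^{m+1}$ we have
\[ \varphi^\star-(\psi\circ\gamma_b)^\star=\pi^me_b,\qquad e_b\in f^\star T_X\otimes K_b. \]
Decompose $(e_b)$ as in \eqref{eqn: decomposition}, and lift each $\overline h_i$ to an element $h_i\in A$. Modulo $\pi^{m+1}$, define
\begin{align*}
\kappa'&=\kappa+\pi^m\textstyle\sum_i h_i\cdot(\kappa\circ\partial_i),\\
\gamma_b'&=\gamma_b+\pi^m\big(\zeta_b+\textstyle\sum_i\overline h_i\,\tilde\partial_i\big),\\
(\psi')^\star&=\psi^\star+\pi^m\xi.
\end{align*}
Each correction is $\pi^m$ times a derivation. As $m\geq1$, all three are ring homomorphisms modulo $\pi^{m+1}$. Moreover $\gamma'_b$ agrees with $\kappa'$ on $\CC$, since $\zeta_b$ kills $\CC$ and $\tilde\partial_i$ extends $\partial_i$.

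We now lift these to all orders. First lift $\kappa'$ from $A/\pi^{m+1}A$ to $A$, using the formal smoothness of $\CC$ over $k$. Then lift each $\gamma'_b$ as a homomorphism of $\CC$-algebras with respect to $\kappa'$. Finally lift $\psi'$. Modulo $\pi^{m+1}$ we have
\[ (\psi'\circ\gamma'_b)^\star-(\psi\circ\gamma_b)^\star=\pi^m\Big(\xi+df(\zeta_b)+\sum_i\overline h_i\,df(\tilde\partial_i)\Big)=\pi^me_b, \]
so the new triple has order $m+1$.

The rings $A$, $B_b$ and $\OO(U)[[\pi]]$ are $\pi$-adically complete. Iterating, we obtain in the limit a triple with $\psi\circ\gamma_b=\varphi$ for all $b$. Its maps $\gamma_b$ are compatible with the field of constants $\kappa$ on $\Vcal$ and the standard one on $\Ucal$. Lemma~\ref{lem: patching} now gives the result.
\end{proof}

\subsection{Smoothing}
Now let $C$ be prestable, with nodes and markings contained in $Z$. Say that two ideals \textbf{agree generically} if each contains $\pi^N$ times the other, for some $N$.

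\begin{definition}\label{def: local smoothing}
A \textbf{local smoothing} of $f$ along $Z$ is a local deformation $\varphi\colon\Vcal\to\Xcal$ together with effective Cartier divisors $P_1,\ldots,P_n$ on $\Vcal$, such that:
\begin{enumerate}[(i)]
\item $P_j$ meets $\widehat C$ in the reduced point $p_j$;
\item the ring $\widehat\OO_{\Vcal,z}[1/\pi]$ is regular for every node $z$;
\item the ideals of $\varphi^{-1}(D_i)$ and of $\sum_jc_{ij}P_j$ agree generically, for every $i$.
\end{enumerate}
\end{definition}

These data can be chosen independently on the connected components of $Z$. None of the three conditions mentions the field of constants.

\begin{proof}[Proof of Theorem~\ref{thm: A}]
We prove the theorem for any mobile $C_0$. The completion of a smoothing along $Z=C\setminus U$ is a local smoothing. Conversely, apply Theorem~\ref{thm: lifting} to a local smoothing. We obtain a family $\Ccal\to\Xcal$ of prestable maps over $R$. By (i), the ring of functions on $P_j$ is a complete discrete valuation ring with uniformiser $\pi$ and residue field $\CC$. Hence $P_j$ defines a section of $\Ccal$ through $p_j$.

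Since $\Ccal$ is proper, each of its points specialises to a closed point $z$ of $C$. It suffices to check the remaining conditions on the rings $\OO_{\Ccal,z}[1/\pi]$. If $z$ is not a node then $\Ccal$ is smooth at $z$. If $z$ is a node then regularity follows from (ii), as completion is faithfully flat. Thus the generic fibre is smooth. Likewise, the ideals of the preimage of $D_i$ and of $\sum_jc_{ij}P_j$ agree generically at $z\in Z$ by (iii). At $z\in U$ they are both the unit ideal.
\end{proof}

\subsection{Sharpness}

\begin{example}\label{ex: sharp}
Fix $g\geq0$. Let $X$ be a projective K3 surface of Picard rank at least two which contains a smooth curve $C$ of genus $g$. The linear system $|C|$ has dimension $g$, so we may assume that $C$ passes through a general $g$-tuple. Choose an ample class $H$ which is not proportional to $C$. Let $\Xcal$ be a deformation of $(X,H)$ along which the class of $C$ does not remain algebraic. Since $\Xcal$ is smooth, the inclusion $C\to X$ has a local smoothing along any finite set. It has no smoothing, even after base change.
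\end{example}

\section{Explicit criteria}\label{sec: criteria}

\noindent We solve the local problem in two cases. In both, $X$ is a smooth variety and $\Xcal$ is the constant family.

\subsection{Contracted components}
Let $D=D_1+\cdots+D_r$ be a simple normal crossings divisor. Let $f\colon C\to X$ be a nonconstant prestable map, and let $\Ccal$ be a deformation of the marked curve over $R$ with smooth generic fibre. There is a contraction
\[ \rho\colon\Ccal\to\overline\Ccal \]
of the components on which $f$ is constant, with $\overline\Ccal$ normal and projective over $R$ \cite[\S6.7]{BLR}. Write $\overline C$ for its special fibre.

\begin{corollary}\label{cor: ghosts}
Suppose that the union of the non-contracted components of $f$ is mobile. Then $f$ has a smoothing if and only if there is a deformation $\Ccal$ as above such that:
\begin{enumerate}[(i)]
\item $f$ factors through a morphism $\overline f\colon\overline C\to X$;
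\item for each $i$, the Weil divisor $\sum_jc_{ij}\rho(p_j)$ on $\overline\Ccal$ is Cartier and restricts to $\overline f{}^\star D_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
A smoothing $\Ccal\to X$ is constant on the fibres of $\rho$, and so factors through $\overline\Ccal$. The pullback of $D_i$ to $\overline\Ccal$ has no vertical components, because mobile components do not map into $D$. It therefore equals $\sum_jc_{ij}\rho(p_j)$.

Conversely, assume (i) and (ii), and choose $U$ and $Z$ as in Theorem~\ref{thm: A}. The set $\rho(Z)$ is finite. For $z\in\rho(Z)$, choose \'etale coordinates at $\overline f(z)$ which include an equation $x_i$ for each $D_i$ through this point. By (ii), and since units lift, we can lift $\overline f{}^\star x_i$ to an equation for $\sum_jc_{ij}\rho(p_j)$ at $z$. Lift the other coordinates arbitrarily. This extends $\overline f$ to a morphism $\Spec\widehat\OO_{\overline\Ccal,z}\to X$. Composing with $\rho$ gives a local smoothing, and we apply Theorem~\ref{thm: A} for mobile $C_0$.
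\end{proof}

This is the analogue, in any genus and for any pair, of the criteria by factorisation through curve singularities in \cite{RSW,BNR1,BC}.

\subsection{Embedded curves}
Theorem~\ref{thm: lifting} applies equally to Hilbert schemes.

\begin{corollary}
Let $C\subset X_\CC$ be an integral projective curve of arithmetic genus $g$ which passes through a general $(g+1)$-tuple. If each singularity of $C$ is smoothable as an abstract germ, then $C$ is a flat limit of smooth curves in $X_\CC$.
\end{corollary}

\begin{proof}
We may assume that the singular locus $Z$ of $C$ is nonempty. Choose smoothings of the germs over $R$. Since $X$ is smooth, the inclusion extends to a local deformation along $Z$. Theorem~\ref{thm: lifting} gives a morphism $\Ccal\to X_R$, and the generic fibre of $\Ccal$ is smooth as in the proof of Theorem~\ref{thm: A}. This morphism is a closed immersion because its special fibre is.
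\end{proof}

\section{Tails from valuations}\label{sec: tails}

\noindent For the rest of the paper $\Xcal$ is projective. Fix finitely many line bundles on $\Xcal$, one of which is ample. The \textbf{class} of a curve is its tuple of degrees. Let $Y\subseteq X$ be the closure of a connected component of $X^{\sm}$.

\subsection{Arcs}
An \textbf{arc} is a morphism $\alpha\colon\Spec O\to X$ sending the generic point to that of $Y$, where $O$ is a complete discrete valuation ring with algebraically closed residue field. Its valuation $v_\alpha\colon k(Y)^\times\to\ZZ$ is the restriction of the normalised valuation of $O$. It need not be surjective, and may be trivial.

\begin{lemma}\label{lem: arcs}
Let $\alpha$ and $\alpha'$ be arcs with the same valuation $v$. Suppose that their residue fields have the same transcendence degree over the residue field of $v$. Then $\alpha$ and $\alpha'$ are isomorphic as schemes over $X$.
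\end{lemma}

\begin{proof}
Suppose that $v$ has image $e\ZZ$ with $e>0$. Write the completed valuation ring as $E[[s]]$, where $E$ is a coefficient field containing $k$. It embeds in $O$. Extend $E$ to a coefficient field $L$ of $O$. As $L$ is algebraically closed, $s$ has an $e$-th root $u$ in $O$, and then $O=L[[u]]$. Similarly $O'=L'[[u']]$. By hypothesis there is an $E$-isomorphism $L\to L'$. Sending $u$ to $u'$ extends it to an isomorphism of $E[[s]]$-algebras. This is compatible with the two maps to $X$, since it is so at the generic point and $X$ is separated.

If $v$ is trivial, argue in the same way with $E=k(Y)$ and with arbitrary uniformisers $u$ and $u'$.
\end{proof}

Since $k(Y)$ is countable, the lemma applies to any two arcs with residue field $\CC$ and the same valuation.

\subsection{Tails}

\begin{definition}
Let $\alpha\colon\Spec O\to X$ be an arc and let $J\subseteq\{1,\ldots,n\}$. A \textbf{tail of type $(\beta,J)$} on $\alpha$ consists of:
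\begin{enumerate}[(i)]
\item a complete Noetherian local ring $P$, flat over $R_0$, with an isomorphism $P/\pi\cong O$;
\item a projective morphism $\Tcal\to\Spec P$ from an integral scheme, which is an isomorphism away from the closed point and whose fibre $\{\pi=0\}$ is nodal;
\item Cartier divisors $P_j\subset\Tcal$ for $j\in J$, meeting this fibre in distinct reduced points which are not nodes;
\item an $R_0$-morphism $\Tcal\to\Xcal$ which restricts to $\alpha$ on the strict transform of $\Spec O$, has class $\beta$ on the exceptional locus, and pulls $D_i$ back to $\sum_{j\in J}c_{ij}P_j$ where $\pi\neq0$.
\end{enumerate}
It is \textbf{stable} if every exceptional component contracted in $\Xcal$ has at least three special points.
\end{definition}

The ring $P$ is regular of dimension two. The exceptional locus is therefore empty, or a tree of rational curves meeting the strict transform of $\Spec O$ in one point.

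The definition involves no field of constants. By Lemma~\ref{lem: arcs}, if one arc with residue field $\CC$ and valuation $v$ has a tail of type $(\beta,J)$, then they all do. In this case we say that $v$ \textbf{carries} $(\beta,J)$. The following is the precise form of Theorem~\ref{thm: B}.

\begin{theorem}\label{thm: valuations}
Let $f_0\colon C_0\to Y$ be a smooth connected curve of genus $g$ and class $\beta_0$, passing through a general $(g+1)$-tuple. The following are equivalent.
\begin{enumerate}[(i)]
\item One can attach rational trees to $f_0$ and place the markings so as to obtain a prestable map of class $\beta$ which has a smoothing.
\item There is a finite set $Z_0\subset C_0$, containing the preimages of the $D_i$ and of $X\setminus X^{\sm}$, and there are decompositions
\[ \beta=\beta_0+\sum_{z\in Z_0}\beta_z,\qquad\{1,\ldots,n\}=\bigsqcup_{z\in Z_0}J_z, \]
such that $v_z$ carries $(\beta_z,J_z)$ for every $z\in Z_0$.
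\end{enumerate}
\end{theorem}

\begin{proof}
Given a smoothing $\Ccal$, contract the rational trees to obtain a smooth family $\overline\Ccal$ with special fibre $C_0$. For every $z\in C_0$ the scheme
\begin{equation}\label{eqn: tail of family}
\Tcal_z=\Ccal\times_{\overline\Ccal}\Spec\widehat\OO_{\overline\Ccal,z}
\end{equation}
is a tail on the arc of $f_0$ at $z$. This proves (ii).

Conversely, assume (ii). We may assume that $Z_0$ is nonempty, since an arc centred in $X^{\sm}\setminus\bigcup_iD_i$ has a tail of type $(0,\emptyset)$. For each $z\in Z_0$ choose a tail $\Tcal_z\to\Spec P_z$ of type $(\beta_z,J_z)$ on the arc of $f_0$ at $z$. Lift the field $\CC\subset\widehat\OO_{C_0,z}$ to $P_z$. Attaching the exceptional loci to $C_0$ gives a prestable map $f\colon C\to X$ of genus $g$ and class $\beta$. The completions of the $\Tcal_z$ along their closed fibres form a local smoothing of $f$ along the complement of $C_0\setminus Z_0$. Now apply Theorem~\ref{thm: A}.
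\end{proof}

\begin{example}
Let $\Xcal$ be a constant family, and suppose that $X$ has a single singular point $D_1$. Suppose that this point is formally isomorphic to the vertex of the cone over a smooth variety $S\subset\PP^N$, and let $v$ be the order of vanishing at the vertex. Suppose that there is a morphism $\PP^1\to S$ of degree $e$ sending $[1:0]$ to a general point. The binary forms $a_0(t,\pi),\ldots,a_N(t,\pi)$ defining it give a morphism
\[ \Spec\CC[[t,\pi]]\to X \]
under which only the closed point maps to $D_1$. Its restriction to $\pi=0$ has valuation $ev$, so $ev$ carries $(0,\emptyset)$. Now take any smooth curve of genus $g$ through a general $(g+1)$-tuple whose contacts with $D_1$ all have valuation $ev$. By Theorem~\ref{thm: valuations} it is a limit of curves in the smooth locus.
\end{example}

\section{Global counts from local multiplicities}\label{sec: counts}

\subsection{Setup}
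Assume in addition that $\Xcal$ is flat over $R_0$, with geometrically integral generic fibre of dimension $d$. Let $\Omega$ be an algebraic closure of $k(Y)$. Lift the tautological $\Omega$-point of $Y$ to an $R_0$-morphism
\[ y\colon\Spec\Omega[[\pi]]\to\Xcal. \]
The local ring $\OO_{\Xcal,Y}$ is a discrete valuation ring with uniformiser $\pi$, so it embeds in $\Omega[[\pi]]$. Hence $y$ sends the generic point to the generic point of $\Xcal$.

Fix a class $\beta\neq0$. A \textbf{solution} is a map $(\PP^1,p_0,p_1,\ldots,p_n)\to\Xcal$ of class $\beta$ over an algebraic closure of $\Omega((\pi))$, which pulls $D_i$ back to $\sum_{j\geq1}c_{ij}p_j$ and sends $p_0$ to $y$. Incidence conditions, including further points, can be included among the $D_i$. We assume that the number $N$ of isomorphism classes of solutions is finite. After a ramified base change, we may assume that every solution extends to a stable map over $\Omega[[\pi]]$.

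A \textbf{root} is a subfield $L\subset\Omega$ containing $k(Y)$, of the form $L=F(t)$ with $F\supseteq k$ algebraically closed and $t$ transcendental over $F$. It defines a map
\[ C_L=\PP^1_F\to Y, \]
whose class we denote by $\beta_L$. Geometrically, a root is a member through the generic point of a covering family of rational curves with $d-1$ parameters. Each closed point $z\in C_L$ gives an arc, with valuation $v_z$. As $L$ is algebraic over $k(Y)$, the residue field of this arc is an algebraic closure of the residue field of $v_z$.

For such a valuation $v$, define the \textbf{local multiplicity}
\[ m(v;\beta',J)\in\NN\cup\{\infty\} \]
as follows. Take an arc with valuation $v$ whose residue field is algebraic over that of $v$, and count the isomorphism classes of stable tails of type $(\beta',J)$ on it. By Lemma~\ref{lem: arcs} this is independent of the arc.

\begin{theorem}\label{thm: count}
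With the convention $0\cdot\infty=0$, we have
\[ N=\sum_L\ \sum_{(\beta_z,J_z)}\ \prod_{z\in C_L}m(v_z;\beta_z,J_z). \]
The first sum is over roots. The second is over assignments of types to the closed points of $C_L$, almost all equal to $(0,\emptyset)$, such that $\beta_L+\sum_z\beta_z=\beta$ and the $J_z$ partition $\{1,\ldots,n\}$. In each product almost all factors equal $1$.
\end{theorem}

\subsection{Descent of solutions}
A \textbf{rooted family} consists of:
\begin{enumerate}[(i)]
\item a complete discrete valuation ring $S\supseteq R_0$ with uniformiser $\pi$ and algebraically closed residue field;
\item an $n$-marked genus zero stable map $\Ccal\to\Xcal$ of class $\beta$ over $S$, whose generic fibre has smooth source and contact orders $c_{ij}$;
\item a component $C_0$ of the special fibre dominating $Y$, and a $k(Y)$-embedding of its function field into $\Omega$.
\end{enumerate}
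The image of this embedding is a root.

\begin{lemma}\label{lem: descent}
There are exactly $N$ isomorphism classes of rooted families.
\end{lemma}

\begin{proof}
For a rooted family, $\OO_{\Xcal,Y}\to\OO_{\Ccal,C_0}$ is an unramified extension of discrete valuation rings with algebraic residue extension. Hence $y$ has a unique lift $\Spec\Omega[[\pi]]\to\Ccal$ inducing the given embedding. This lift defines an embedding $S\subset\Omega[[\pi]]$ and a marking $p_0$ on the base change of $\Ccal$. We obtain a solution.

Conversely, take a solution and forget $p_0$. This gives an $\Omega[[\pi]]$-point of the stack of $n$-marked stable maps to $\Xcal$, which we lift to an \'etale chart. Let $E\subset\Omega((\pi))$ be the residue field of the image of the generic point. The curve over $E$ dominates $\Xcal$. If $E$ had transcendence degree at least $d$ over $k((\pi))$, then spreading out would give a positive-dimensional family of solutions. So its transcendence degree is $d-1$, and $p_0$ is transcendental over $E$. In particular no nontrivial automorphism of the $n$-marked map fixes $p_0$. Solutions thus have no automorphisms, and their stable models over $\Omega[[\pi]]$ are unique.

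The stable map is defined over the discrete valuation ring $E\cap\Omega[[\pi]]$. Let $S\subset\Omega[[\pi]]$ be the completion of its strict henselisation, and let $\Ccal$ be the resulting curve over $S$. The residue field $F$ of $S$ has transcendence degree at most $d-1$ over $k$. The marking $p_0$ gives a morphism $\Spec\Omega[[\pi]]\to\Ccal$. The image of the closed point has residue field containing $k(Y)$, of transcendence degree $d$. It is therefore the generic point of a component $C_0$, and $F$ has transcendence degree exactly $d-1$. This is a rooted family which gives back the solution.

Suppose finally that a rooted family over $S'\subset\Omega[[\pi]]$ gives the same solution. As $S'$ is strictly henselian, the lift to the \'etale chart is defined over $S'$. Hence $S\subseteq S'$, and the family over $S'$ is pulled back from $S$. The two residue fields are algebraically closed of transcendence degree $d-1$, so they coincide. Both rings are complete with uniformiser $\pi$, so $S=S'$.
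\end{proof}

\subsection{Proof of Theorem~\ref{thm: count}}
Fix a root $L=F(t)$. The map $C_L\to Y$ is defined over a finitely generated subfield of $F$, over which it spreads out to a generically finite morphism of $k$-varieties. There is therefore a dense affine open subset $U\subset C_L$ which is a limit of \'etale schemes over $X^{\sm}\setminus\bigcup_iD_i$.

A stable tail of type $(0,\emptyset)$ has no exceptional locus. For $z\in U$ there is exactly one such tail: its ring $P$ must be the completed strict henselisation of $\Xcal$ at the image of $z$. This proves that almost all factors equal $1$.

Fix an assignment of types, and shrink $U$ so that all its points have type $(0,\emptyset)$. A rooted family with root $L$ determines a stable tail at each point of $C_L$, by \eqref{eqn: tail of family}. By Lemma~\ref{lem: descent}, it remains to show that every choice of stable tails of the given types at the points outside $U$ arises from a unique rooted family.

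Attach the exceptional loci of these tails to $C_L$. We obtain a stable map $f\colon C\to X$ of genus zero over $F$. The completed tails form a thickening $\Vcal$ of $\widehat C$ over $\Xcal$. By the invariance of \'etale morphisms under nilpotent thickenings, $U$ has a thickening $\Ucal$ over $\Xcal$ which is unique up to unique isomorphism. For the same reason there are unique morphisms $\Spf B_b\to\Ucal$ over $\Xcal$ lifting the Laurent expansions. Lemma~\ref{lem: patching}(i) gives schemes $C_m$. Since $H^0(C,\OO_C)=F$ and $H^1(C,\OO_C)=0$, the ring
\[ S=\varprojlim_m H^0(C_m,\OO_{C_m}) \]
is a complete discrete valuation ring with uniformiser $\pi$ and residue field $F$. A coefficient field of $S$ lifts the $F$-structure of $C$, so the rest of Lemma~\ref{lem: patching} gives a family $\Ccal\to\Xcal$ over $S$. As in the proof of Theorem~\ref{thm: A}, its generic fibre is smooth and has the required contact orders. Its tails are the given ones, because a tail is determined by its completion.

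Conversely, take any rooted family with these tails. Its $\pi$-adic completion restricts to $\Ucal$ over $U$. By \eqref{eqn: MV} and flatness, its structure sheaf modulo $\pi^m$ is then $\OO_{C_m}$ for every $m$. It is therefore isomorphic to the family just constructed. \qed

\end{document}
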